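\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,stmaryrd}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\def\eps{\varepsilon}
\def\na{\nabla}
\def\p{\partial}
\def\Rr{\mathbb{R}}
\def\Tt{\mathbb{T}}
\def\Zz{\mathbb{Z}}
\def\Cc{\mathbb{C}}
\def\cM{\mathcal{M}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\def\cX{\mathcal{X}}
\def\RT{\mathrm{RT}}
\def\jr{\llbracket\rho\rrbracket}
\def\jm{\llbracket\mu\rrbracket}
\numberwithin{equation}{section}

\title{Lipschitz solutions of the two-phase Muskat problem need not be smooth}
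\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The two-phase Muskat problem is considered for periodic graphs of large slope. We prove that a bounded slope and the Rayleigh--Taylor condition do not imply smoothing, even in two dimensions. For any porous compact set and any sufficiently large finite viscosity ratio, there is a stable Lipschitz solution whose singular set is exactly that set on a whole time interval. The singular set can have any dimension less than one, and no weak solution with the same datum removes it instantly. There are also analytic stable solutions with a common slope bound and a common lifespan whose curvature is arbitrarily large at all times. In the positive direction, we prove that the $L^2$ energy of every smooth stable solution is convex in time, for all slopes, viscosities and dimensions.
\end{abstract}
\maketitle

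\section{Introduction}

\subsection{The Muskat problem}
Two immiscible fluids with constant densities $\rho^\pm$ and viscosities $\mu^\pm>0$ fill a porous medium. They are separated by a graph $\Sigma_t=\{y=\eta(x,t)\}$ over $\Tt^d=\Rr^d/\Zz^d$ and occupy
\[
\Omega_t^\pm=\{(x,y)\in\Tt^d\times\Rr:\ \pm(y-\eta(x,t))>0\}.
\]
Let $e_y$ be the vertical unit vector, $n$ the upward unit normal to $\Sigma_t$, and $n_y=n\cdot e_y$. The velocity $u$ is square integrable and obeys Darcy's law
\begin{equation}\label{Darcy}
\mu^\pm u^\pm+\na p^\pm=-\rho^\pm e_y,\qquad \dv u^\pm=0\quad\text{in }\Omega^\pm_t.
\end{equation}
In the absence of surface tension, the conditions on $\Sigma_t$ are
\begin{equation}\label{interface}
p^+=p^-,\qquad u^+\cdot n=u^-\cdot n,\qquad \p_t\eta=\sqrt{1+|\na\eta|^2}\,u^\pm\cdot n.
\end{equation}
We write $\jr=\rho^--\rho^+$ and $\jm=\mu^--\mu^+$, and we always assume $\jr>0$. The problem is parabolic where the Rayleigh--Taylor function
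\begin{equation}\label{def:RT}
\RT=-(\na p^--\na p^+)\cdot n=\jr n_y+\jm\,u\cdot n
\end{equation}
is positive. When $\jm\ne0$ we set
\begin{equation}\label{def:U}
b=\jr/\jm,\qquad U=u+be_y,
\end{equation}
so that $\RT=\jm\,U\cdot n$. We say that the Rayleigh--Taylor condition holds \emph{with constant $c$} at a point of $\Sigma_t$ if
\begin{equation}\label{RTc}
\RT\ge c\,|\jm|\,\big(|U^+|+|U^-|\big)>0.
\end{equation}
This means that $U$ crosses the interface in the stable direction, at an angle bounded from below.

For $d=1$ we shall also use a notion of solution which allows the fluids to overturn or mix.

\begin{defi}\label{def:weak}
A weak solution is a pair $(m,u)$, with $0\le m\le1$ weakly-$*$ continuous in time and $u\in L^\infty([0,T];L^2(\Tt\times\Rr))$, such that
\[
\p_tm+\dv(mu)=0,\qquad \dv u=0,\qquad \curl(\mu u+\rho e_y)=0
\]
in distributions, where $\mu=\mu^++\jm m$ and $\rho=\rho^++\jr m$. A graph $\eta$ is a weak solution if this holds with $m=1_{\{y<\eta\}}$.
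\end{defi}

\subsection{Main results}
The rescaling $\eta\mapsto\lambda^{-1}\eta(\lambda x,\lambda t)$ preserves both the equations and the slope. For arbitrary viscosities, stable solutions exist locally in all subcritical Sobolev spaces \cite{NP}. At the critical level, they exist globally for small data in the Wiener algebra \cite{GGPS} and in $\dot B^1_{\infty,1}$ \cite{Ng}, and locally for large stable data in $B^{1+1/p}_{p,1}(\Rr)$ \cite{AMW}. In all these spaces the slope is continuous. A basic question for a large data theory is whether a \emph{bounded} slope, together with the Rayleigh--Taylor condition, already produces regularity.

For equal viscosities the known results point to a positive answer. The slope can blow up \cite{CCFGL}, but a solution stays smooth while its slope is bounded and uniformly continuous \cite{CGSV}. Cameron \cite{Cam} proved that slopes less than one give $\|\p_x^2\eta(t)\|_{L^\infty}\le C/t$. Instant smoothing is also known for $C^1$ data \cite{CNX}, for a class of data with large slope \cite{CCHNX}, and for small corners \cite{GGHP}.

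The one-phase problem $\mu^+=\rho^+=0$ behaves differently. There an acute corner persists for a positive \emph{waiting time} \cite{KLV,APW,AK}, and waiting has been studied for more general rough domains by means of the comparison principle \cite{CK}. With two phases there is no comparison principle. The closest earlier works are \cite{BV}, which gives sufficient conditions for waiting at an isolated corner in a bounded domain, and \cite{Vas}, which treats contact points with a fixed boundary.

Our main result answers the above question in the negative for large finite viscosity ratios. A compact set $K\subset\Tt$ is called \emph{$\nu$-porous} if every interval of length $r\le1$ contains a point at distance at least $\nu r$ from $K$. Finite sets are porous, and so are the central Cantor sets of every dimension less than one.

\begin{theo}\label{theo:main}
Let $d=1$ and $\nu\in(0,\frac12)$. There exist positive constants $L$, $M$ and $c$, depending only on $\nu$, with the following property. If
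\[
\max\{\mu^-/\mu^+,\ \mu^+/\mu^-\}\ge M,
\]
then there exists $T>0$ such that the following hold for every nonempty $\nu$-porous compact set $K\subset\Tt$.

1) There is a weak solution $\eta$, Lipschitz on $\Tt\times[0,T]$, with $|\p_x\eta|\le L$. On $(\Tt\setminus K)\times[0,T]$ it is a classical solution, real analytic in $x$, and satisfies \eqref{RTc}. For all $x_0\in K$ and $t\in[0,T]$ we have $\eta(x_0,t)=-bt$, and $\eta(\cdot,t)$ is not differentiable at $x_0$.

2) Let $(m,u)$ be any weak solution with $m(0)=1_{\{y<\eta(x,0)\}}$. Then there exists $T_1>0$ such that for all $x_0\in K$ and $t\in[0,T_1]$,
\[
\liminf_{r\to0}\ \inf_{H}\ \frac1{r^2}\int_{B_r(x_0,-bt)}|m(t)-1_H|>0,
\]
where the infimum is taken over all half-planes $H$.

3) For every $\tau\in(0,c]$ there is a classical solution $\eta^\tau$ on $\Tt\times[0,T]$, real analytic in $x$, which satisfies $|\p_x\eta^\tau|\le L$ and \eqref{RTc} everywhere, and
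\[
\operatorname*{osc}_{|x-x_0|\le\tau/c}\p_x\eta^\tau(x,t)\ge c\qquad\forall x_0\in K,\ t\in[0,T].
\]
\end{theo}

Part 2) shows that the singularities are forced by the datum and do not come from a poor choice of solution. Part 3) concerns smooth solutions only. It shows that no modulus of continuity for the slope at positive times, and in particular no bound of Cameron's type, can follow from a slope bound and \eqref{RTc}. There is no gain in the Sobolev scale either.

\begin{coro}\label{coro:Hs}
Let $s>1$. For all sufficiently large viscosity ratios there is a solution as in Theorem \ref{theo:main}, part 1), such that $\eta(\cdot,t)\notin H^s(\Tt)$ for every $t\in[0,T]$.
\end{coro}

Parts 1) and 3) and Corollary \ref{coro:Hs} extend to every $d\ge1$ by taking solutions independent of $x_2,\dots,x_d$.

Our second result is an estimate which does survive for all slopes. The energy and the dissipation are
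\[
E(t)=\frac{\jr}2\int_{\Tt^d}\eta^2dx,\qquad D(t)=\sum_\pm\int_{\Omega_t^\pm}\mu^\pm|u^\pm|^2dxdy.
\]
It is classical that $E'=-D$; see \cite{CCGS,HP}. For the one-phase problem, Alazard, Meyrignac and Smets \cite{AMS} discovered that $D$ decreases as well; see also \cite{AB}. The same is true with two phases.

\begin{theo}\label{theo:convex}
Let $d\ge1$, let $\mu^\pm>0$ be arbitrary, and set $\gamma^\pm=\sqrt{\mu^\pm}/(\sqrt{\mu^+}+\sqrt{\mu^-})$. Every solution $\eta\in C^1([0,T];C^\infty(\Tt^d))$ satisfies
\begin{equation}\label{eq:convex}
\frac{dD}{dt}=-\int_{\Sigma_t}\RT\,|\gamma^+u^++\gamma^-u^-|^2dS-\gamma^+\gamma^-\jr\int_{\Sigma_t}n_y|u^+-u^-|^2dS.
\end{equation}
Consequently, as long as $\RT\ge0$, the energy $E$ is convex and $D(t)\le\min\{D(0),E(0)/t\}$.
\end{theo}

For equal viscosities $\RT>0$ on every graph, so the conclusion holds for all smooth solutions.

\begin{rema}
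Theorem \ref{theo:main} is about the persistence of singularities. It does not decide whether a smooth solution can \emph{create} a singularity while its slope stays bounded, and it says nothing about equal or comparable viscosities. The constants $L$ and $M$ are large and have not been optimized. Note also that \eqref{RTc} controls the direction of $U$ but not its size. In our solutions both $U$ and $\RT$ tend to zero at $K$.
\end{rema}

\subsection{The method of proof}
In the frame moving with velocity $-be_y$, gravity disappears \cite{ST} and the interface is carried by $U$. If $U=o(r)$ at distance $r$ from a point, then the small scales around that point do not have time to move. This is the mechanism behind one-phase waiting times. With two phases, a corner does not force such decay. At a corner of opening $\varphi$, separation of variables gives potentials homogeneous of degree $\gamma$ whenever
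\[
\sin(\pi\gamma)=\pm\frac{\jm}{\mu^++\mu^-}\sin\big((\pi-\varphi)\gamma\big).
\]
For either sign there is a root in $(\frac12,\frac32)$, whereas one needs $\gamma>2$. The reason is that if one fluid fills a narrow sector, the other fills a wide one.

We use instead an interface with deep valleys and tall peaks at every scale around $K$, so that \emph{both} fluids reach $K$ only through narrow channels. Suppose that the lower fluid is the more viscous one. The valleys make its velocity decay at $K$. The peaks, which are much taller, prevent the upper fluid from carrying a cross flow to small scales. Such a flow would violate the Rayleigh--Taylor condition.

The proof compares the pressure in the lower fluid and the stream function in the upper fluid with solutions of Dirichlet problems. Passing from one scale to the next then gives a system of inequalities \eqref{system}, which is triangular up to the viscosity ratio. This system yields both the decay of $U$ and \eqref{RTc}. The decay is stable under perturbations of the interface, and a reflection formula extends the normal velocity to a complex neighborhood of $\Tt\setminus K$. The solutions are then given by the abstract Cauchy--Kovalevskaya theorem. Theorem \ref{theo:convex} follows from a weighted sum of the Rellich identities of the two fluids.

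Section \ref{section:prelim} collects the classical estimates that we use. Section \ref{section:velocity} contains the decay, sign and contraction properties of the velocity. Theorems \ref{theo:main} and \ref{theo:convex} are proved in Sections \ref{section:proof} and \ref{section:convex}.

\section{A review of elliptic estimates in Lipschitz domains}\label{section:prelim}

Let $h:\Tt\to\Rr$ satisfy $|h'|\le L$. We denote its graph by $\Sigma$ and the two sides by $\Omega^\pm$, and we regard periodic objects as defined on $\Rr^2$. Set
\[
Q_r=Q_r(x_0)=\{|x-x_0|<r,\ |y-h(x)|<r\},\qquad Q_r^\pm=Q_r\cap\Omega^\pm,
\]
and write $\|\cdot\|_Q$ for the $L^2(Q)$ norm. The reflection $\iota(x,y)=(x,2h(x)-y)$ is bi-Lipschitz, fixes $\Sigma$ and exchanges $Q_r^+$ and $Q_r^-$. Unless otherwise stated, constants in this section depend only on $L$.

\subsection{Harmonic functions}
If $v\in H^1(Q_R^\pm)$ is harmonic and vanishes on $\Sigma$, then local boundedness and the inequalities of Poincar\'e and Caccioppoli give
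\begin{equation}\label{Cacc}
\sup_{Q^\pm_{R/2}}|v|\le C\|\na v\|_{Q_R^\pm},\qquad \|\na v\|_{Q^\pm_{R/2}}\le C\sup_{Q_R^\pm}|v|.
\end{equation}
Let $w$ be the periodic harmonic function in $\Omega^-$ such that $w=0$ on $\Sigma$ and $\na w+e_y$ is square integrable over a period. By the maximum principle, $w>0$ and $w\ge\min h-y$. We set
\[
a(r)=w(x_0,h(x_0)-r).
\]
By Harnack's inequality, $a(r)$ and $a(2r)$ are comparable and $a(1)\ge C^{-1}$. The next statement combines \eqref{Cacc} with the Carleson estimate and the H\"older continuity of $v/w$ up to the boundary.

\begin{prop}[{\cite{JK}, \cite[Chapter 11]{CS}}]\label{prop:BH}
We have $\sup_{Q_r^-}w+\|\na w\|_{Q_r^-}\le Ca(r)$. Moreover, there exists $\alpha=\alpha(L)>0$ with the following property. If $v\in H^1(Q_R^-)$ is harmonic and vanishes on $\Sigma$, then for some $k\in\Rr$ and all $r\le R/8$,
\[
|k|\le C\frac{\|\na v\|_{Q_R^-}}{a(R)},\qquad
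\frac{\|\na(v-kw)\|_{Q_r^-}}{a(r)}\le C\Big(\frac rR\Big)^\alpha\frac{\|\na v\|_{Q_R^-}}{a(R)}.
\]
\end{prop}

\subsection{Measurable coefficients}
\begin{prop}[\cite{Mey}]\label{prop:Meyers}
Let $\mu$ be measurable with $0<\eps\le\mu\le1$. There exist $q=q(\eps)>2$ and $C=C(\eps,L)$ such that every $H^1$ solution of $\dv(\mu\na\psi)=0$ in $Q_r$ satisfies
\[
\|\na\psi\|_{L^q(Q_{r/2})}\le Cr^{\frac2q-1}\|\na\psi\|_{Q_r}.
\]
\end{prop}

\section{The velocity near an oscillating interface}\label{section:velocity}

The reflection $y\mapsto-y$ exchanges $\mu^+$ and $\mu^-$ and replaces $\rho^\pm$ by $-\rho^\mp$. It preserves $\jr$ and $\RT$, so we may assume $\mu^+<\mu^-$, that is, $b>0$. Since $\rho-b\mu$ is constant, $\mu U$ is a gradient. This remains true for weak solutions. We replace $y$ by $y+bt$ and $\eta$ by $h=\eta+bt$, rescale time so that $b=1$, and divide the viscosities by $\mu^-$. Then
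\begin{equation}\label{eq:U}
\mu U=-\na P,\qquad U=(-\p_y\psi,\p_x\psi),\qquad
\mu=\begin{cases}1&\text{in }\Omega^-,\\ \eps:=\mu^+/\mu^-&\text{in }\Omega^+,\end{cases}
\end{equation}
where $P$ and $\psi$ are locally $H^1$ across $\Sigma$. For a Lipschitz graph $h$, the Lax--Milgram theorem gives a solution, unique up to constants, of
\begin{equation}\label{eq:psi}
\dv(\mu\na\psi)=0,\qquad \psi-x\ \text{periodic},\qquad \na(\psi-x)\in L^2(\Tt\times\Rr).
\end{equation}
The corresponding $P$ is periodic, because the circulation of $\mu U$ along a horizontal period is independent of $y$ and square integrable in $y$. The Muskat problem becomes
\begin{equation}\label{eq:h}
\p_th=\p_x\big[\psi(x,h(x,t))\big].
\end{equation}
Time plays no role in the rest of this section. Constants $c$ and $C$ depend only on $\nu$, while $C_\eps$ may also depend on $\eps$.

\subsection{The interfaces}
Fix a nonempty $\nu$-porous set $K$ and $\tau\in[0,\frac12]$. Set
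\[
\omega(x)=\dist(x,K)+\tau\le1,\qquad D_\sigma=\{\xi\in\Cc:\ |\IM\xi|<\sigma\,\omega(\RE\xi)\}.
\]
For complex $\xi$ we write $\omega(\xi)=\omega(\RE\xi)$. We need a holomorphic substitute for $\omega$.

\begin{lemm}\label{lemm:delta}
There exist an absolute constant $c_*>0$ and a continuous periodic function $\delta$ such that $\omega/8\le\delta\le9\omega$ on $\Rr$. Moreover, $\delta$ extends holomorphically to the union of the discs $|\xi-x|<c_*\omega(x)$, and $|\delta(x)/\delta(\xi)-1|\le\frac12$ on each such disc.
\end{lemm}
\begin{proof}
Set $\delta=0$ where $\omega=0$, and elsewhere $\delta=1/I$ with
\[
I(\xi)=\int_\Rr\frac{\omega(s)^2\,ds}{\big((\xi-s)^2+\omega(s)^2\big)^2}.
\]
Let $x$ be real with $\omega(x)>0$, and put $\varrho^2=(x-s)^2+\omega(s)^2$. Since $\omega$ is $1$-Lipschitz, $2\varrho^2\ge\max\{\omega(x),|x-s|\}^2$. Hence $I(x)\le\int\varrho^{-2}ds\le8/\omega(x)$. The range $|x-s|\le\omega(x)/2$ alone gives $I(x)\ge1/(9\omega(x))$. If $|\xi-x|\le\omega(x)/10$, then $|(\xi-s)^2-(x-s)^2|\le\varrho^2/3$. Thus $I$ is holomorphic on this disc and $|I(\xi)|\le\frac94I(x)$. The last assertion follows from Cauchy's estimate.
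\end{proof}

Put $\beta=\nu/1000$. Choose $\lambda\ge1$ and then $\Lambda\ge1$ such that
\begin{equation}\label{choice}
2e^{-\beta\lambda/2}\le\beta^5,\qquad 2e^{-\beta\Lambda/2}\le\beta^{80\lambda+1}.
\end{equation}
The initial interface is
\begin{equation}\label{def:h0}
h_0=\delta\big(\Lambda\cos^2(\pi\log\delta)-\lambda\sin^2(\pi\log\delta)\big),
\end{equation}
with $h_0=0$ where $\omega=0$. By Lemma \ref{lemm:delta} and Cauchy's estimates,
\begin{equation}\label{h0bounds}
|h_0(\xi)|\le C\omega(x),\qquad |h_0'(\xi)|\le L-1,\qquad |h_0''(\xi)|\le C/\omega(x)\qquad\text{if }|\xi-x|<\tfrac12c_*\omega(x),
\end{equation}
for some $L=L(\nu)$.

Let $\cX_\sigma$ be the Banach space of periodic holomorphic functions $g$ on $D_\sigma$, real on the real axis, with
\[
\|g\|_\sigma=\sup_{D_\sigma}\big(\omega^{-2}|g|+\omega^{-1}|g'|\big)<\infty.
\]
We extend such $g$ by zero where $\omega=0$. Let $\sigma_0=\sigma_0(\nu)\le\frac1{16}$ be a small number, fixed below. We call $h=h_0+g$ \emph{admissible} if $\|g\|_\sigma\le\sigma_0$ for some $\sigma\in[\sigma_0/2,\sigma_0]$. On the real axis, an admissible $h$ is $L$-Lipschitz and
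\begin{equation}\label{hbounds}
-10\lambda\omega\le h\le10\Lambda\omega,\qquad |h''|\le C/\omega.
\end{equation}

We identify $\Rr^2$ with $\Cc$ and set $Z(\xi)=\xi+ih(\xi)$. By \eqref{h0bounds}, we have $h'(\xi)=h'(x)+O(\sigma_0)$ whenever $\xi\in D_\sigma$ and $|\xi-x|\le(L+1)\sigma_0\omega(x)$. Hence, for $\xi=x+is\in D_\sigma$,
\[
\IM Z(\xi)-h(\RE Z(\xi))=s\big(1+h'(x)^2+O(\sigma_0)\big).
\]
We fix $\sigma_0$ so small that the following hold whenever $\omega(x)>0$.
\begin{itemize}
\item[(Z1)] If $\xi=x+is\in D_\sigma$ and $\pm s>0$, then $Z(\xi)\in Q^\pm_{\omega(x)/2}(x)$ and $\dist(Z(\xi),\Sigma)\ge c|s|$.
\item[(Z2)] On the disc $\Delta_x=\{|\xi-x|<\sigma_0\omega(x)/4\}\subset D_{\sigma_0/2}$ we have $|Z'-Z'(x)|\le\frac12$. Thus $Z$ is bi-Lipschitz on $\Delta_x$, and $Q_{c\omega(x)}(x)\subset Z(\frac12\Delta_x)\subset Z(\Delta_x)\subset Q_{\omega(x)}(x)$.
\end{itemize}

\begin{lemm}\label{lemm:peaks}
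Let $h$ be admissible, $0<r\le1$ and $\omega(x_0)\le\beta r$. Then each of the intervals $[x_0-r,x_0-\beta r]$ and $[x_0+\beta r,x_0+r]$ contains a point where $h\ge\beta\Lambda r$ and a point where $h\le-\beta\lambda r$.
\end{lemm}
\begin{proof}
By porosity, $\delta\ge\nu r/8$ somewhere in $[x_0,x_0+r]$, while $\delta(x_0)\le9\beta r<\nu r/24$. So on this interval $\delta$ takes all values in $[\nu r/24,\nu r/8]$. Since $3>e$, one of these values has $\log\delta\in\Zz$ and another has $\log\delta\in\Zz+\frac12$. At the corresponding points $h_0$ equals $\Lambda\delta$ and $-\lambda\delta$, and $|g|\le\sigma_0\omega\le\delta/2$. There we also have $\omega\ge\delta/9\ge2\beta r$, so their distance to $x_0$ is at least $\beta r$. The left interval is treated in the same way.
\end{proof}

\subsection{Decay and the Rayleigh--Taylor condition}
In this subsection $h$ is admissible and $0<\eps\le1$. Below the scale $\omega$, solutions are smooth uniformly in $\eps$.

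\begin{lemm}\label{lemm:local}
Let $\omega=\omega(x)>0$ and let $\psi\in H^1(Q_\omega(x))$ solve $\dv(\mu\na\psi)=0$. Then $\psi$ is smooth up to $\Sigma$ from both sides in $Z(\frac34\Delta_x)$, and in this set
\[
\omega|\na\psi|+\omega^2|\na^2\psi|\le C\|\na\psi\|_{Q_\omega(x)}.
\]
Likewise $\omega^2|\na^2w|\le C\|\na w\|_{Q^-_\omega(x)}$ in $Z(\frac34\Delta_x)\cap\Omega^-$.
\end{lemm}
\begin{proof}
On the upper half of $\Delta_x$ put $f^+(\xi)=\psi(Z(\xi))$ and $f^-(\xi)=\psi(Z(\bar\xi))$. These functions are harmonic, and $f^+-f^-$ vanishes on the diameter. By conformal invariance of the equation, tested with even functions, $\eps f^++f^-$ has zero normal derivative there. So both combinations extend harmonically to $\Delta_x$. Each $f^\pm$ is a linear combination of them with coefficients bounded by one, and interior estimates apply. For $w$ we use the odd extension of $w\circ Z$.
\end{proof}

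Above the scale $\omega$, the peaks and valleys produce decay, which is faster in the upper phase.

\begin{lemm}\label{lemm:channel}
Let $0<r\le R\le1$ and $r\ge\omega(x_0)$. Then
\begin{equation}\label{decay:a}
C^{-1}(r/R)^{80\lambda}\le a(r)/a(R)\le C(r/R)^5.
\end{equation}
If $v\in H^1(Q_R^+)$ is harmonic and vanishes on $\Sigma$, then
\begin{equation}\label{decay:+}
\|\na v\|_{Q_r^+}\le C(r/R)^{80\lambda+1}\|\na v\|_{Q_R^+}.
\end{equation}
\end{lemm}
\begin{proof}
We may assume that $r/R$ is small. Set
\[
G^+_\ell=\{|x-x_0|<\ell,\ h(x)<y<\beta\Lambda\ell\},\qquad G^-_\ell=\{|x-x_0|<\ell,\ -\beta\lambda\ell<y<h(x)\}.
\]
By \eqref{hbounds}, we have $Q^\pm_\ell\subset G^\pm_{C\ell}$ and $G^\pm_\ell\subset Q^\pm_{C\ell}$ when $\ell\ge\omega(x_0)$.

Let $S(\ell)=\sup_{G^+_\ell}|v|$, and suppose $\omega(x_0)/\beta\le\ell\le R/(2C)$. Lemma \ref{lemm:peaks} gives points $x_-<x_0<x_+$ with $\beta\ell\le|x_\pm-x_0|\le\ell$ and $h(x_\pm)\ge\beta\Lambda\ell$. The boundary of $G^+_\ell\cap\{x_-<x<x_+\}$ is contained in $\Sigma\cup\{y=\beta\Lambda\ell\}$. On this set the maximum principle gives
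\[
|v|\le2S(\ell)\cos\Big(\frac{x-x_0}\ell\Big)e^{(y-\beta\Lambda\ell)/\ell}.
\]
Therefore $S(\beta\ell)\le2e^{-\beta\Lambda/2}S(\ell)\le\beta^{80\lambda+1}S(\ell)$ by \eqref{choice}. Iterating and using \eqref{Cacc}, we obtain \eqref{decay:+}. The same argument for $w$ in $G^-_\ell$, with the valleys in place of the peaks, gives $a(r)\le C(r/R)^5\sup_{Q_R^-}w$. With Proposition \ref{prop:BH}, this is the upper bound in \eqref{decay:a}.

If $s\ge20\lambda r$, then by \eqref{hbounds} the disc of center $(x_0,-s)$ and radius $s/(40\lambda)$ lies in $\Omega^-$. The gradient estimate for positive harmonic functions gives $|\p_s\log w(x_0,-s)|\le80\lambda/s$. We integrate from $20\lambda r$ to $20\lambda R$. By Harnack's inequality, the values of $w$ at the endpoints are comparable to $a(r)$ and $a(R)$. This proves the lower bound.
\end{proof}

It is essential that the exponent $80\lambda$ does not depend on $\Lambda$. We now couple the two phases.

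\begin{prop}\label{prop:main}
There exists $\eps_0=\eps_0(\nu)>0$ such that the following hold for $\eps\le\eps_0$.

1) If $\psi\in H^1(Q_R)$ solves $\dv(\mu\na\psi)=0$, then for $0<r\le R\le1$ with $r\ge\omega(x_0)$,
\begin{equation}\label{decay}
\|\na\psi\|_{Q_r}\le C_\eps(r/R)^4\|\na\psi\|_{Q_R}.
\end{equation}

2) The solution of \eqref{eq:psi} satisfies $U\cdot n\ge c(|U^+|+|U^-|)>0$ at every point of $\Sigma$ where $\omega>0$.
\end{prop}
\begin{proof}
\emph{Step 1: from one scale to the next.} Let $U$ and $P$ be associated with $\psi$ as in \eqref{eq:U}. For $\theta\le\frac18$ to be chosen, put $r_j=\theta^jR$ and $a_j=a(r_j)$. We consider only indices with $r_j\ge\omega(x_0)$. Given $k_0\in\Rr$, we shall define numbers $k_j$ inductively, and we set
\[
X_j=\frac{\|U\|_{Q^+_{r_j}}}{a_j},\qquad Y_j=\frac{\|\na(P-k_jw)\|_{Q^-_{r_j}}}{a_j}.
\]
Note that $\|U\|_{Q^-_{r_j}}\le C(|k_j|+Y_j)a_j$ and $\|\na P\|_{Q^+_{r_j}}=\eps X_ja_j$.

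Let $v_1$ be harmonic in $Q^+_{r_j}$ with the boundary values of $\psi\circ\iota$. By Dirichlet's principle, $\|\na v_1\|_{Q^+_{r_j}}\le C(|k_j|+Y_j)a_j$. The function $\psi-v_1$ vanishes on $\Sigma$. Applying \eqref{decay:+} to it and using the lower bound in \eqref{decay:a}, we get
\[
X_{j+1}\le C\theta X_j+C\theta^{-80\lambda}(|k_j|+Y_j).
\]
Next let $v_2$ be harmonic in $Q^-_{r_j}$ with the boundary values of $P\circ\iota$, so that $\|\na v_2\|_{Q^-_{r_j}}\le C\eps X_ja_j$. We apply Proposition \ref{prop:BH} to $P-k_jw-v_2$ and put $k_{j+1}=k_j+k$. This gives
\[
|k_{j+1}-k_j|\le C(Y_j+\eps X_j),\qquad Y_{j+1}\le C\theta^\alpha Y_j+C\theta^{-80\lambda}\eps X_j.
\]
Fixing $\theta=\theta(\nu)$ small, we obtain $A=A(\nu)\ge1$ such that
\begin{equation}\label{system}
X_{j+1}\le\tfrac14X_j+A(|k_j|+Y_j),\qquad Y_{j+1}\le\tfrac14Y_j+A\eps X_j,\qquad |k_{j+1}-k_j|\le A(Y_j+\eps X_j).
\end{equation}

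\emph{Step 2: decay.} Take $k_0=0$ and put $W_j=Y_j+\sqrt\eps X_j$. If $4A^2\sqrt\eps\le1$, then \eqref{system} gives
\[
W_{j+1}\le\tfrac12W_j+A\sqrt\eps|k_j|,\qquad |k_{j+1}|\le|k_j|+AW_j.
\]
So $|k_j|+2AW_j$ at most doubles at each step. By \eqref{decay:a},
\[
\|U\|_{Q_{r_j}}\le C_\eps2^j\frac{a_j}{a_0}\|U\|_{Q_R}\le C_\eps\theta^{4j}\|U\|_{Q_R}.
\]
This proves \eqref{decay}.

\emph{Step 3: the unit scale.} Now let $\psi=x+\phi$ solve \eqref{eq:psi}, and take $R=1$ and $k_0=1$. In this step, norms over $\Omega^\pm$ are taken over one period. Testing the equation with $\phi$ gives
\[
\int\mu|\na\phi|^2=-(1-\eps)\int_{\{\min h<y<h(x)\}}\p_x\phi,
\]
so $\|\na\phi\|_{\Omega^-}\le C$. Since $\phi$ is harmonic in $\Omega^+$, comparison with $\phi\circ\iota$ gives $\|\na\phi\|_{\Omega^+}\le C$. Hence $X_0\le C$.

The function $P-w$ is harmonic in $\Omega^-$, has finite energy, and equals $P$ on $\Sigma$. Let $\bar P$ be the mean of $P$ on $Q_1^+$. Comparing $P-\bar P-w$ with $(1+y-h(x))_+\,(P\circ\iota-\bar P)$ and using Poincar\'e's inequality, we find
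\[
\|\na(P-w)\|_{\Omega^-}\le C\|\na P\|_{Q_1^+}\le C\eps.
\]
Hence $Y_0\le C\eps$. We can therefore fix $B=B(\nu)\ge8A$ such that
\begin{equation}\label{cone}
k_j>0,\qquad X_j\le Bk_j,\qquad Y_j\le4AB\eps k_j
\end{equation}
holds for $j=0$.

\emph{Step 4: all scales.} Assume \eqref{cone} for some $j$, and let $10A^2B\eps\le1$. Then \eqref{system} gives $k_{j+1}\ge k_j/2$ and
\[
X_{j+1}\le(\tfrac14B+2A)k_j\le Bk_{j+1},\qquad Y_{j+1}\le2AB\eps k_j\le4AB\eps k_{j+1}.
\]
So \eqref{cone} holds for all indices under consideration.

Let $\omega=\omega(x_0)>0$, let $z_0=(x_0,h(x_0))$, and let $j$ be the last index with $r_j\ge\omega$. Put $N=k_ja_j/\omega>0$ and $F=\na(P-k_jw)$. By \eqref{cone} and Lemma \ref{lemm:local},
\[
|U^\pm(z_0)|\le CN,\qquad \|F\|_{Q^-_\omega}\le C\eps N\omega,\qquad |\na F|\le CN/\omega\quad\text{in }Q^-_{c\omega}.
\]
Averaging $F$ over $Q^-_{c\sqrt\eps\omega}$, we get $|F(z_0)|\le C\sqrt\eps N$. By \eqref{hbounds}, $\Omega^-$ contains a disc of radius $c\omega$ tangent to $\Sigma$ at $z_0$. Hopf's lemma and Harnack's inequality then give $-\p_nw(z_0)\ge ca_j/\omega$. Therefore
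\[
U\cdot n(z_0)=-k_j\p_nw(z_0)-F(z_0)\cdot n\ge(c-C\sqrt\eps)N.
\]
This proves 2) if $\eps_0$ is small.
\end{proof}

\subsection{Contraction}
Fix $\eps\le\eps_0$. Let $\mu_0$ and $\psi_0$ be the viscosity and the stream function associated with $h_0$. In this subsection the boxes $Q_r$ refer to $h_0$.

Suppose that $\dv(\mu_0\na\phi)=\dv F$ in $Q_R$. We compare $\phi$ with the solution of the homogeneous equation with the same boundary values. By \eqref{decay},
\begin{equation}\label{Campanato}
\|\na\phi\|_{Q_r}\le C_\eps(r/R)^4\|\na\phi\|_{Q_R}+C_\eps\|F\|_{Q_R},\qquad \omega(x_0)\le r\le R\le1.
\end{equation}
Define the Morrey norm
\[
\|F\|_\cM=\|F\|_{L^2(\Tt\times\Rr)}+\sup\big\{r^{-3}\|F\|_{Q_r(x_0)}:\ x_0\in\Tt,\ 0<r\le1,\ r\ge\omega(x_0)\big\}.
\]
For $F\in L^2$, let $\cT F=\na\phi$, where $\phi$ is the periodic finite energy solution of $\dv(\mu_0\na\phi)=\dv F$. Then $\cT$ is bounded on $L^2$. Iterating \eqref{Campanato} with a fixed ratio $r/R\le1/(2C_\eps)$ shows that $\cT$ is also bounded on $\cM$, with norm depending only on $\nu$ and $\eps$.

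For an admissible $h=h_0+g$, let $\psi_g$ solve \eqref{eq:psi} and set
\[
\cV(g)(x)=\p_x\big[\psi_g(x,h(x))\big]\qquad\text{where }\omega(x)>0.
\]

\begin{prop}\label{prop:contraction}
There exists $R_*=R_*(\nu,\eps)\in(0,\sigma_0]$ such that the following holds. If $\sigma_0/2\le\sigma'<\sigma\le\sigma_0$ and $\|g_1\|_\sigma,\|g_2\|_\sigma<R_*$, then $\cV(g_1)$ and $\cV(g_2)$ extend to elements of $\cX_{\sigma'}$, and
\[
\|\cV(g_1)\|_{\sigma'}\le\frac{C_\eps}{\sigma-\sigma'},\qquad
\|\cV(g_1)-\cV(g_2)\|_{\sigma'}\le\frac{C_\eps}{\sigma-\sigma'}\|g_1-g_2\|_\sigma.
\]
\end{prop}
\begin{proof}
\emph{Step 1: real estimates.} Fix $\chi\in C_c^\infty(\Rr)$ with $0\le\chi\le1$, $|\chi'|\le1$ and $\chi(y)=1$ for $|y|\le\|h_0\|_{L^\infty}+1$. The map $\Phi_g(x,y)=(x,y+\chi(y)g(x))$ is bi-Lipschitz. It takes the phases and boxes of $h_0$ to those of $h_0+g$. The function $\widetilde\psi_g=\psi_g\circ\Phi_g$ solves
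\[
\dv\big(\mu_0(I+B_g)\na\widetilde\psi_g\big)=0.
\]
Here the matrix $B_g$ is supported in a fixed horizontal strip, $B_0=0$, and $\|B_{g_1}-B_{g_2}\|_{L^\infty}\le C\|g_1-g_2\|_\sigma$. Thus $F_g=\na(\widetilde\psi_g-\psi_0)\in L^2$ satisfies
\[
F_g=-\cT\big(\mu_0B_g(\na\psi_0+F_g)\big).
\]
By \eqref{decay}, $\|\na\psi_0\|_{Q_r}\le C_\eps r^3$ for $\omega(x_0)\le r\le1$. For $R_*$ small, the right-hand side is therefore a contraction in $F_g$, both on $L^2$ and on $\cM$. It follows that
\begin{equation}\label{Morrey}
\|\na\widetilde\psi_g\|_{Q_r}\le C_\eps r^3,\qquad
\|\na(\widetilde\psi_{g_1}-\widetilde\psi_{g_2})\|_{Q_r}\le C_\eps r^3\|g_1-g_2\|_\sigma,\qquad \omega(x_0)\le r\le1.
\end{equation}

\emph{Step 2: holomorphic extension.} Let $Z_g$ be the map $Z$ associated with $h=h_0+g$. By (Z1), the function
\[
G_g(\xi)=(\p_x\psi_g-i\p_y\psi_g)(Z_g(\xi))\,Z_g'(\xi)
\]
is holomorphic in $D_\sigma\setminus\Rr$. By Lemma \ref{lemm:local} it has boundary values from above and below, equal to
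\[
\cV(g)-i\,(-h',1)\cdot\na\psi_g^\pm.
\]
The transmission condition reads $\eps\,\p_n\psi_g^+=\p_n\psi_g^-$. Hence the formula
\begin{equation}\label{reflection}
\cV(g)(\xi)=\frac{\eps\,G_g(\xi)+\overline{G_g(\bar\xi)}}{1+\eps},\qquad \xi\in D_\sigma,\ \IM\xi>0,
\end{equation}
has the correct real boundary values. By Schwarz reflection it extends $\cV(g)$ holomorphically to $D_\sigma$.

Let $\xi=x+is\in D_\sigma$ and $\omega=\omega(x)$. We use \eqref{Morrey} with $r=\omega$. If $|s|\le\sigma_0\omega/8$ we combine it with Lemma \ref{lemm:local}, and otherwise with (Z1) and interior estimates. In both cases,
\begin{equation}\label{Vbound}
|\cV(g)|\le C_\eps\omega^2\quad\text{in }D_\sigma.
\end{equation}

\emph{Step 3: differences.} We claim that
\begin{equation}\label{Vdiff}
|\cV(g_1)-\cV(g_2)|\le C_\eps\omega^2\|g_1-g_2\|_\sigma\quad\text{in }D_\sigma.
\end{equation}
Suppose first that $|s|\ge\sigma_0\omega/8$. By (Z1) there is a disc $\mathcal B$ with center $Z_0(\xi)$ and radius $c\omega$ such that $2\mathcal B$ lies in $Q_\omega^+(x)$ or in $Q^-_\omega(x)$. If $R_*$ is small, then $\Phi_{g_j}$ moves the points of $2\mathcal B$ by less than one eighth of the radius of $\mathcal B$, and $Z_{g_j}(\xi)\in\frac18\mathcal B$. In particular $\psi_{g_j}$ is harmonic in $\frac32\mathcal B$, and by \eqref{Morrey},
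\[
|\na\psi_{g_j}|\le C_\eps\omega^2,\qquad |\na^2\psi_{g_j}|\le C_\eps\omega\quad\text{in }\mathcal B.
\]
The chain rule and \eqref{Morrey} also give
\[
\big\|(\na\psi_{g_1})\circ\Phi_{g_1}-(\na\psi_{g_2})\circ\Phi_{g_2}\big\|_{\frac12\mathcal B}\le C_\eps\omega^3\|g_1-g_2\|_\sigma.
\]
Since $|\Phi_{g_1}-\Phi_{g_2}|\le C\omega^2\|g_1-g_2\|_\sigma$ on $\mathcal B$, we may replace $\Phi_{g_2}$ by $\Phi_{g_1}$ in this estimate. So $\na(\psi_{g_1}-\psi_{g_2})$ obeys the same $L^2$ bound on $\frac14\mathcal B$. By the mean value property it is at most $C_\eps\omega^2\|g_1-g_2\|_\sigma$ on $\frac18\mathcal B$. Finally,
\[
|Z_{g_1}(\xi)-Z_{g_2}(\xi)|+\omega|Z_{g_1}'(\xi)-Z_{g_2}'(\xi)|\le\omega^2\|g_1-g_2\|_\sigma.
\]
These bounds control $G_{g_1}(\xi)-G_{g_2}(\xi)$, and \eqref{reflection} gives \eqref{Vdiff} outside $D_{\sigma_0/8}$.

In $D_{\sigma_0/8}$ we apply the maximum principle to $(\cV(g_1)-\cV(g_2))/\delta^2$. This function is holomorphic and periodic, and it is bounded by \eqref{Vbound} and Lemma \ref{lemm:delta}. If $\tau>0$, we have just estimated it on the whole boundary. If $\tau=0$, each component of $D_{\sigma_0/8}$ is a rhombus, and we have estimated it on the boundary except at two vertices. This suffices for a bounded function, and \eqref{Vdiff} follows.

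For $\xi\in D_{\sigma'}$, the disc of center $\xi$ and radius $(\sigma-\sigma')\omega(\xi)/2$ lies in $D_\sigma$. The proposition now follows from \eqref{Vbound}, \eqref{Vdiff} and Cauchy's estimate.
\end{proof}

\section{Proof of Theorem \ref{theo:main}}\label{section:proof}

We use the abstract Cauchy--Kovalevskaya theorem in the following form.

\begin{theo}[\cite{Nir,Nis}]\label{theo:CK}
Let $(\cX_\sigma)_{\sigma_0/2\le\sigma\le\sigma_0}$ be Banach spaces with $\cX_\sigma\subset\cX_{\sigma'}$ and $\|\cdot\|_{\sigma'}\le\|\cdot\|_\sigma$ for $\sigma'<\sigma$. Suppose that for all $\sigma'<\sigma$ the map $\cV$ sends $\{\|g\|_\sigma<R_*\}$ into $\cX_{\sigma'}$, with
\[
\|\cV(0)\|_{\sigma'}\le\frac{C_*}{\sigma_0-\sigma'},\qquad \|\cV(g_1)-\cV(g_2)\|_{\sigma'}\le\frac{C_*}{\sigma-\sigma'}\|g_1-g_2\|_\sigma.
\]
Then there exists $T=T(\sigma_0,R_*,C_*)>0$ such that the problem $\p_tg=\cV(g)$, $g(0)=0$ has a solution $g\in C^1([0,T];\cX_{3\sigma_0/4})$ with $\|g(t)\|_{3\sigma_0/4}<R_*$.
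\end{theo}

\subsection{The graph solutions}
Take $M=1/\eps_0$. By Proposition \ref{prop:contraction} and Theorem \ref{theo:CK}, equation \eqref{eq:h} has a solution $h=h_0+g$ on $\{\omega>0\}\times[0,T]$. The time $T$ depends only on $\nu$ and $\eps$, and not on $\tau$ or $K$. Each $h(\cdot,t)$ is admissible. So it is $L$-Lipschitz, and on $\{\omega>0\}$ it is analytic and satisfies \eqref{RTc} by Proposition \ref{prop:main}.

Let $x_0\in K$, $0<r\le1$, $r\ge\tau/\beta$ and $k\in\Rr$. Then there exist $x_1,x_2\in[x_0-r,x_0+r]$ such that
\begin{equation}\label{osc}
|h(x_2,t)-h(x_1,t)-k(x_2-x_1)|\ge2\beta r.
\end{equation}
Indeed, if $k\ge0$ we take from Lemma \ref{lemm:peaks} a peak $x_1<x_0$ and a valley $x_2>x_0$. If $k<0$ we take a valley $x_1<x_0$ and a peak $x_2>x_0$.

For $0<\tau\le\beta$ the solution is analytic on all of $\Tt$. By \eqref{osc} with $r=\tau/\beta$ and $k=\p_xh(x_0,t)$, the slope oscillates by at least $\beta$ on $[x_0-r,x_0+r]$. This proves part 3).

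Now let $\tau=0$. Then $h=0$ on $K\times[0,T]$, which means $\eta=-bt$ there. Since \eqref{osc} holds for all small $r$, the function $h(\cdot,t)$ is not differentiable at any point of $K$. By \eqref{Vbound}, $h$ is Lipschitz in time.

It remains to check that the equation holds across $K$. We first show that $U$ is bounded. Consider a point $(x,y)$ with $s=|y-h(x,t)|\in(0,\frac12]$. If $s<c\omega(x)$, we use Lemma \ref{lemm:local} and \eqref{Morrey}. Otherwise $r=\max\{2s,\omega(x)\}\le Cs$, and the mean value property and \eqref{Morrey} give $|U|\le C_\eps r^3/s\le C_\eps$. For $s>\frac12$ we use the $L^2$ bound on $U-e_y$. Thus $\psi$ is Lipschitz in space, and so is $x\mapsto\psi(x,h(x,t))$.

A porous set has no density points, so $K$ has measure zero and \eqref{eq:h} holds almost everywhere. For every test function $\zeta$ we obtain
\[
\frac d{dt}\int_{\{y<h\}}\zeta=\int_\Tt\zeta(x,h)\,\p_x[\psi(x,h)]\,dx=\int_{\{y<h\}}U\cdot\na\zeta.
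\]
So $h$ is a weak solution, and part 1) is proved.

\begin{proof}[Proof of Corollary \ref{coro:Hs}]
We may assume $s<\frac32$. Let $K\subset[0,\frac12]$ be a central Cantor set of dimension $\kappa\in(3-2s,1)$. For small $r$ there are at least $cr^{-\kappa}$ disjoint intervals $J$ of length $2r$ centered on $K$. By \eqref{osc} and the Cauchy--Schwarz inequality, $\int_J|\p_xh-k|^2\ge2\beta^2r$ for every $k$. Hence
\[
\sum_J\iint_{J\times J}\frac{|\p_xh(x,t)-\p_xh(x',t)|^2}{|x-x'|^{2s-1}}\,dxdx'\ge cr^{3-2s-\kappa}.
\]
The left-hand side is at most a constant times $\|h(t)\|^2_{H^s}$, and the right-hand side tends to infinity as $r\to0$.
\end{proof}

\subsection{Arbitrary weak solutions}
Let $\tau=0$, and let $(m,U)$ be a weak solution, written in the normalized variables, with $m(0)=m_0=1_{\{y<h_0\}}$. For almost every $t$, a local stream function solves $\dv(\mu\na\psi)=0$, where $\mu=\eps+(1-\eps)m$. Fix $x_0\in K$. With the boxes of $h_0$, and for $T_1$ to be chosen, set
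\[
e(r)=\operatorname*{ess\,sup}_{t\le T_1}\|U(t)\|_{Q_r(x_0)}.
\]
By Definition \ref{def:weak}, $e(1)\le A_1$ for some $A_1$ independent of $x_0$ and $T_1$.

Let $\chi\ge0$ be a cutoff supported in $Q_r$, equal to one on $Q_{r/2}$, with $|\na\chi|\le C/r$. We test the transport equation with $\zeta=(y-h_0(x))\chi$. Since $|\na\zeta|\le C$ and $(m-m_0)\zeta=|m-m_0||y-h_0|\chi$, we find
\[
\int_{Q_{r/2}}|m(t)-m_0|\,|y-h_0|\le Ctr\,e(r).
\]
Splitting $Q_{r/2}$ at $|y-h_0|=(te(r))^{1/2}$ gives
\begin{equation}\label{transport}
\frac1{r^2}\int_{Q_{r/2}}|m(t)-m_0|\le C\Big(\frac{te(r)}{r^2}\Big)^{1/2},\qquad t\le T_1.
\end{equation}

Suppose that $e(r)\le A_1r^3$ for some $r\le1$. By H\"older's inequality, Proposition \ref{prop:Meyers} and \eqref{transport},
\[
\|(\mu_0-\mu)\na\psi\|_{Q_{r/2}}\le C_\eps(A_1T_1)^{\frac14-\frac1{2q}}e(r).
\]
We apply \eqref{Campanato} in $Q_{r/2}$ with $F=(\mu_0-\mu)\na\psi$. For $\theta\le\frac12$ this gives
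\[
e(\theta r)\le C_\eps\Big(\theta^4+(A_1T_1)^{\frac14-\frac1{2q}}\Big)A_1r^3.
\]
Choose first $\theta$ and then $T_1$ so small that the right-hand side is at most $A_1(\theta r)^3$. These choices do not depend on $r$ or $x_0$. By induction, $e(r)\le\theta^{-3}A_1r^3$ for all $r\le1$. Then \eqref{transport} yields
\[
\lim_{r\to0}\frac1{r^2}\int_{Q_r(x_0)}|m(t)-m_0|=0\qquad\forall t\le T_1.
\]

So $m(t)$ and $m_0$ have the same blow-ups at $(x_0,0)$. Along any sequence $r\to0$, a subsequence of $r^{-1}h_0(x_0+r\,\cdot)$ converges locally uniformly to a Lipschitz function vanishing at the origin. By \eqref{osc}, the limit is not linear on any neighborhood of the origin. Its subgraph therefore does not agree with a half-plane in the unit disc. The indicators of half-planes form a compact subset of $L^1(B_1)$, and part 2) follows. \qed

\section{Proof of Theorem \ref{theo:convex}}\label{section:convex}

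We return to the original variables. Put $f^\pm=p^\pm+\rho^\pm y$, so that $\mu^\pm u^\pm=-\na f^\pm$ and $f^--f^+=\jr y$ on $\Sigma_t$. By elliptic regularity, $f^\pm$ and $\p_tf^\pm$ are bounded and smooth up to $\Sigma_t$, and their gradients decay exponentially as $|y|\to\infty$.

On $\Sigma_t$ write $u^\pm=vn+T^\pm$ with $T^\pm$ tangential, and let $e$ be the tangential part of $e_y$. Differentiating the jump of $f$ along $\Sigma_t$, and the relation $p^+=p^-$ along the normal motion, we get
\begin{equation}\label{jumps}
\mu^-T^--\mu^+T^+=-\jr e,\qquad \p_tf^--\p_tf^+=\RT\,v.
\end{equation}
Integration by parts gives $D=-\int_{\Sigma_t}v(f^--f^+)dS=-E'$. In the same way, the transport formula and \eqref{jumps} give
\begin{equation}\label{D'}
\begin{aligned}
-\frac{dD}{dt}&=2\int_{\Sigma_t}v(\p_tf^--\p_tf^+)dS-\int_{\Sigma_t}v\big(\mu^-|u^-|^2-\mu^+|u^+|^2\big)dS\\
&=\int_{\Sigma_t}\Big(2\RT\,v^2-\jm v^3-v\big(\mu^-|T^-|^2-\mu^+|T^+|^2\big)\Big)dS.
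\end{aligned}
\end{equation}
In each fluid the field $|u|^2e_y-2(u\cdot e_y)u$ is divergence free. This yields the two Rellich identities
\begin{equation}\label{Rellich}
\int_{\Sigma_t}\Big(n_y\big(|T^\pm|^2-v^2\big)-2v\,T^\pm\cdot e\Big)dS=0.
\end{equation}
We multiply them by $\jr\gamma^\pm$ and add them to \eqref{D'}. Set $S=\gamma^+T^++\gamma^-T^-$. By \eqref{def:RT} and \eqref{jumps}, the integrand becomes
\[
\RT\,v^2+\jr n_y\big(\gamma^+|T^+|^2+\gamma^-|T^-|^2\big)+v\Big(\jm|S|^2-\mu^-|T^--S|^2+\mu^+|T^+-S|^2\Big).
\]
We have $|T^\mp-S|=\gamma^\pm|T^+-T^-|$, and the weights satisfy $\mu^-(\gamma^+)^2=\mu^+(\gamma^-)^2$. So the last two terms cancel. Moreover,
\[
\gamma^+|T^+|^2+\gamma^-|T^-|^2=|S|^2+\gamma^+\gamma^-|T^+-T^-|^2.
\]
The integrand therefore equals
\[
\RT\,(v^2+|S|^2)+\gamma^+\gamma^-\jr n_y|T^+-T^-|^2,
\]
which proves \eqref{eq:convex}. If $\RT\ge0$, then $E''=-D'\ge0$, and $tD(t)\le\int_0^tD\le E(0)$. \qed

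\end{document}
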